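# Scattering rigidity for Wong's equations with unknown metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paternain, Uhlmann and Zhou proved that, for a known metric in dimension $n\ge3$ and under convexity assumptions, the lens data of a coloured particle determine the Yang–Mills potential. Under the same convexity assumptions we determine the manifold, the metric and the potential simultaneously, using only the exit points of the particles. We also prove local and global lens rigidity when convexity holds only along a two-dimensional plane of directions. The proof combines a Carleman estimate for the linearized problem, in which any polynomial loss is allowed, with a quadratic iteration.

## 1. Introduction

### 1.1 Setting

All objects are $C^\infty$. Let $G$ be a compact matrix Lie group, possibly trivial. Its Lie algebra $\mathfrak g$ carries an Ad-invariant inner product and has centre $\mathfrak z$. As in [PUZ], we fix an adjoint orbit $\mathcal O$ that spans $\mathfrak g$.

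A *system* $(M,g,A)$ is a compact connected Riemannian manifold of dimension $n\geq3$ with nonempty boundary, together with a $\mathfrak g$-valued one-form $A$. Put $F=dA+A\wedge A$. Wong's equations
$$
g(\nabla_{\dot\gamma}\dot\gamma,\,\cdot\,)=\langle F(\dot\gamma,\,\cdot\,),\xi\rangle,\qquad \dot\xi+[A(\dot\gamma),\xi]=0
$$
define a flow $\Phi_t$, with generator $X$, on the *states* $\phi=(z,v,\xi)\in SM\times\mathcal O$.

For a strictly inward state $\phi$ over $\partial M$, let $\ell(\phi)\in(0,\infty]$ be the first return time to $\partial M$. When it is finite, $\mathcal S(\phi)=\Phi_{\ell(\phi)}\phi$ is the *scattering relation*, and its base point $\mathcal E(\phi)\in\partial M$ is the *exit point*. The pair $(\mathcal S,\ell)$ is the *lens data*.

Whenever we compare two systems $(M,g,A)$ and $(\tilde M,\tilde g,\tilde A)$, we assume that $\partial M=\partial\tilde M$ and $i^*g=i^*\tilde g$, where $i$ is the boundary inclusion. Boundary vectors are identified through their tangential and normal components. Equality of partially defined maps includes equality of their domains.

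The systems are *equivalent* if there are a diffeomorphism $\psi:M\to\tilde M$ and a map $u:M\to G$ with
$$
\psi^*\tilde g=g,\qquad \psi^*\tilde A=u^{-1}du+u^{-1}Au,\qquad (\psi,u)=(\mathrm{id},1)\ \text{ on }\partial M. \tag{1.1}
$$
Then $\Psi(z,v,\xi)=(\psi(z),d\psi\,v,u^{-1}\xi u)$ maps trajectories to trajectories, so the lens data agree.

A function $\rho$ on $M$ is *strictly YM-convex* if
$$X^2\rho=\operatorname{Hess}\rho(v,v)+\langle F(v,\nabla\rho),\xi\rangle>0\quad\text{on }SM\times\mathcal O .$$
Near the boundary put $x=-\operatorname{dist}(\cdot,\partial M)$. The boundary is *strictly YM-convex* if $X^2x>0$ at all states tangent to it.

### 1.2 Previous results

* Paternain, Uhlmann and Zhou [PUZ] assume that $(\tilde M,\tilde g)=(M,g)$, that $i^*A=i^*\tilde A$, that the boundary is strictly YM-convex for both systems, and that the first system has a strictly YM-convex function. They show that equal lens data imply gauge equivalence. They also prove a local version.
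* Stefanov, Uhlmann and Vasy [SUV21] treat unknown metrics without a field. They prove local rigidity at strictly convex boundary points, and global lens rigidity under a strictly convex foliation.
* For magnetic fields ($G=U(1)$), Zhou [Z1] recovers the field and a conformal factor from lens data under convexity assumptions. The conformal class must be known. Simple magnetic systems are rigid in dimension two, in a conformal class, in the analytic category, and locally near generic systems [DPSU]. See [HV] for non-simple analytic systems.

To my knowledge, recovery of an arbitrary smooth metric together with the field under convexity assumptions was open even for $G=U(1)$.

### 1.3 New results

**Theorem A.** *Suppose both systems have strictly YM-convex boundary and $(M,g,A)$ has a strictly YM-convex function.*

*(a) If $i^*A=i^*\tilde A$ and $\mathcal E=\tilde{\mathcal E}$, then the systems are equivalent.*

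*(b) If $\mathcal S=\tilde{\mathcal S}$, with no assumption on $i^*A$ and $i^*\tilde A$, the same conclusion holds except that $u|_{\partial M}$ takes values in $\exp\mathfrak z$. In particular, the systems are equivalent if $\mathfrak g$ is semisimple.*

Part (a) uses no travel times, exit velocities or exit colours. If $(\tilde M,\tilde g)=(M,g)$, then $\psi$ is an isometry fixing the boundary, hence the identity. So (a) contains the main theorem of [PUZ].

We next weaken the convexity assumptions. A *fan* at $p$ is a set
$$\mathcal F=\{(p,v,\xi): v\in\Pi,\ |v|=1,\ \xi\in\Xi\},$$
where $\Pi\subset T_pM$ is a 2-plane and $\Xi\subset\mathcal O$ is a nonempty finite set spanning $\mathfrak g$. The fan is *convex for* $\rho$ if $X\rho=0$ and $X^2\rho>0$ on $\mathcal F$. If $d\rho(p)\neq0$, this depends only on the cooriented level set of $\rho$ through $p$. At a boundary point, *convex* means convex for $x$.

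**Theorem B.** *Let $\mathcal F$ be a convex fan at $p\in\partial M$. Suppose that $i^*A=i^*\tilde A$ near $p$ and that $\mathcal S=\tilde{\mathcal S}$ at the inward states near $\mathcal F$. Suppose also that either $\ell=\tilde\ell$ at these states, or $\mathcal F$ is convex for the second system too. Then (1.1) holds for some $(\psi,u)$ defined near $p$.*

For semisimple groups, no condition on the field remains.

**Corollary C.** *Let $G$ be connected and semisimple. Suppose the second fundamental form of $\partial M$ for $g$ has two positive eigenvalues at $p$. If the lens data agree near $S_p\partial M\times\mathcal O$, then (1.1) holds near $p$.*

**Theorem D.** *Suppose there is a function $\rho:M\to(-\infty,0]$ with $\rho^{-1}(0)=\partial M$ such that:*

1. *the critical set $Z$ of $\rho$ equals its minimum set, and is a submanifold of codimension at least two;*
2. *at every $p\notin Z$ there is a fan $\mathcal F_p$ that is convex for $\rho$;*
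3. *for interior $p\notin Z$, each trajectory starting in $\mathcal F_p$ reaches $\partial M$ transversally in both time directions, and until then satisfies $\rho(\gamma(t))>\rho(p)$ for $t\ne0$.*

*Let a second system satisfy $i^*\tilde A=i^*A$ and $\tilde{\mathcal S}=\mathcal S$. Assume that either $\tilde\ell=\ell$, or the fans $\mathcal F_p$, $p\in\partial M$, are convex for it too. Then the systems are equivalent.*

For $n\ge4$, Theorems B and D apply beyond the setting of [SUV21] even when $G$ is trivial.

**Example.** Let $(M_0,g_0)$ have dimension at least three, strictly convex boundary and a strictly convex function. Let $(M_1,g_1)$ be *any* closed connected manifold and $w$ *any* positive function on $M_0$. Then $(M_0\times M_1,\ g_0+w^2g_1)$ is lens rigid. Indeed, the slices $M_0\times\{\mathrm{pt}\}$ are totally geodesic. So Theorem D applies with fans tangent to these slices and with the function $\rho$ on $M_0$ constructed in §5.2.

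The boundary here need not be convex. If $\max w>\max_{\partial M_0}w$, Clairaut's relation shows that an open set of geodesics is trapped. For comparison, Croke [C] proved scattering rigidity of flat $D^k\times S^1$, $k\ge 2$, and of some related products.

### 1.4 Method and credit

The use of nearly tangent curves and exponential weights is due to Uhlmann and Vasy [UV], and the scaling in §2 is Vasy's [V]. Ellipticity modulo potential fields in this localized setting appears in [SUV18, Z2]. Using only enough curves for their conormals to cover all directions goes back to [SU08]. Combining a quadratic remainder with interpolation is an idea of [SU05]. The layer stripping follows [SUV21, PUZ].

The main new step is the iteration in §3, which is in the spirit of De Giorgi's. It replaces pseudo-linearization. As a result we need only the true linearization, which is exactly gauge invariant, and we can afford any finite loss of derivatives. No earlier rigidity theorem is used.

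## 2. A Carleman estimate for the linearized problem

### 2.1 Statement

Work near $0\in\mathbb R^n$. Write $z=(x,y)\in\mathbb R\times\mathbb R^{n-1}$, $v=(\lambda,\omega)$ and $w=(v,\xi)=(\lambda,w')$. We use three finite-dimensional complex spaces:

* $E_1$, the linear forms in $w$;
* $E_2$, the quadratic forms in $w$ that vanish when $v=0$;
* $E_2'\subset E_2$, the forms independent of $\lambda$.

Thus $E_2=\lambda E_1\oplus E_2'$. Separating the parts even and odd in $v$, and using that $\Xi$ spans $\mathfrak g$, gives the following fact.

**(P)** *Let $O=-O$ be a subset of a subspace $W\subset\mathbb R^n$ that generates a cone with nonempty interior in $W$. If $f\in E_2$ vanishes on $O\times\Xi$, then it vanishes on $W\times\mathfrak g$.*

In coordinates,
$$X=v\cdot\partial_z+\sum_l Q^l(z,w)\,\partial_{w^l},\qquad w^0=\lambda,\quad Q^l(z,\cdot)\in E_2 .$$
Hence $X$ maps $E_1$-valued functions of $z$ to $E_2$-valued ones. In this section we assume:

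**(H1)** $g(0)$ is Euclidean, and no $Q^l$ contains the monomial $\lambda^2$.

**(H2)** $q(\omega,\xi):=Q^0(0,(0,\omega,\xi))>0$ on $\overline\Omega\times\Xi$. Here $\Omega=-\Omega\subset S^{n-2}$ is open and contains the unit circle of a 2-plane $\Pi$.

The second part of (H1) says that the $x$-lines are affinely parametrized geodesics.

Fix $\pi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ with $|\pi|\le2$ and $\pi(z)=z$ for $|z|\le1$. Replace $z$ by $\pi_r(z)=r\pi(z/r)$ in the coefficients $Q^l$ and $g$. The resulting $X^r$ and $g^r$ are defined over all of $\mathbb R^n$. They agree with $X$ and $g$ over the ball $B_r$, and have constant coefficients outside a compact set. We do not need $X^r$ to come from a system.

Let $(\gamma(t),w(t))$, with $\gamma(t)=(x(t),y(t))$, be the trajectory of $X^r$ starting at
$$\phi(z,\lambda,\omega,\xi)=\Big(z,\ \frac{(\lambda,\omega)}{|(\lambda,\omega)|_{g^r(z)}},\ \xi\Big),\qquad \omega\in S^{n-2},\ \xi\in\Xi .$$
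For small $r$, (H2) gives a positive lower bound for $\ddot x$ when $\omega\in\Omega$ and $|t|,|\lambda|\le t_r$, for some $t_r>0$. So in this range, uniformly in $z$,
$$x(t)\ge x(0)+q_0t^2-C_0\lambda^2 \tag{2.1}$$
with constants $q_0,C_0>0$.

Write $\gamma(t)-z=t(\Gamma^0,\Gamma')$ with $\Gamma$ smooth. Put $s=t|\Gamma'|$, $\mu=\Gamma^0/|\Gamma'|$ and $\sigma=\Gamma'/|\Gamma'|$, so that
$$\gamma(t)=z+s(\mu,\sigma). \tag{2.2}$$
At $t=0$ we have $(s,\mu,\sigma)=(0,\lambda,\omega)$ and $\partial_ts>0$. After decreasing $t_r$, the map $(t,\lambda,\omega)\mapsto(s,\mu,\sigma)$ is therefore a diffeomorphism of $\{|t|,|\lambda|\le t_r\}\times S^{n-2}$ onto its image, with bounds uniform in $z$.

Fix $\chi\in C_c^\infty(-t_r,t_r)$ equal to $1$ near $0$. For an $E_2$-valued function $f$, define
$$If(z,\lambda,\omega,\xi)=\int\chi(t)\,f(\gamma(t),w(t))\,dt .$$

**Proposition 2.1.** *If $r$ is small enough, there are $C,N$ such that, for all small $h>0$ and all $f\in C_c^\infty(B_r;E_2')$,*
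$$\sup_z e^{x/h}|f(z)|\le Ch^{-N}\sup e^{x/h}\,|\partial_z^\beta If(z,\lambda,\omega,\xi)| . \tag{2.3}$$
*The supremum on the right is over $|\beta|\le N$, $z\in\mathbb R^n$, $|\lambda|\le\sqrt h$, $\omega\in\Omega$ and $\xi\in\Xi$.*

The proof compares $I$ with a translation-invariant model. Below, $\|\cdot\|_j$ is the $H^j(\mathbb R^n)$ norm, and $j>n/2+2$ is a fixed integer.

### 2.2 A class of operators

Let $\mathscr K$ be the space of smooth matrix functions $K(z,s,\mu,\sigma)$ on $\mathbb R^n\times\mathbb R^2\times S^{n-2}$ whose derivatives of all orders decay rapidly in $(s,\mu)$, uniformly in $(z,\sigma)$. Give it the corresponding seminorms, and put
$$T_KY(z)=\int K(z,s,\mu,\sigma)\,Y(z+s(\mu,\sigma))\,ds\,d\mu\,d\sigma .$$
Set $\vartheta=(\mu,\sigma)/\langle\mu\rangle\in S^{n-1}$, where $\langle\mu\rangle=(1+\mu^2)^{1/2}$. Then $d\mu\,d\sigma=\langle\mu\rangle^nd\vartheta$.

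**Lemma 2.2.** *(a) The norm of $T_K:H^j\to H^{j+1}$ is bounded by a seminorm of $K$.*

*(b) If $K=0$ for $|s|\le1$, the same is true of $T_K:H^{j-1}\to H^{j+1}$.*

*(c) If $K$ is independent of $z$, then $T_K$ is a Fourier multiplier $\mathsf n(\zeta)$, and $\langle\zeta\rangle\mathsf n(\zeta)$ extends continuously to the radial compactification of $\mathbb R^n$. Its value at infinity in the direction $\hat\zeta$ is*
$$2\pi\int_{S^{n-1}\cap\hat\zeta^\perp}\langle\mu\rangle^{n-1}K(0,\mu,\sigma)\,d\vartheta .$$

*Proof.* Let $\hat K(z,\tau,\mu,\sigma)=\int e^{is\tau}K\,ds$. The symbol of $T_K$ is
$$\int_{S^{n-1}}\langle\mu\rangle^n\,\hat K(z,\langle\mu\rangle\,\zeta\cdot\vartheta,\mu,\sigma)\,d\vartheta .$$
The integrand is $O(\langle\zeta\cdot\vartheta\rangle^{-2})$, so the symbol is $O(\langle\zeta\rangle^{-1})$. Differentiating the symbol in $z$ or $\zeta$ replaces $K$ by another element of $\mathscr K$, so all derivatives obey the same bound. The Calderón–Vaillancourt theorem (a symbol with bounded derivatives gives an $L^2$-bounded operator, with norm controlled by finitely many of them) now gives (a).

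In case (b), use $s(\mu,\sigma)$ as the integration variable on each of $\{s\ge1\}$ and $\{s\le-1\}$. The integral kernel is then a Schwartz function of $z'-z$, uniformly with all $z$-derivatives. This proves (b).

For (c), slice the sphere by $\tau=\zeta\cdot\vartheta$ and apply dominated convergence and Fourier inversion. ∎

### 2.3 The model

For $b\in C_c^\infty((-1,1)\times\Omega)$ and $\xi\in\Xi$, write $q=q(\sigma,\xi)$ and
$$K_0=e^{-s\mu}\,b(\mu-qs/2,\sigma)\ \mathrm{ev}_{(\mu+qs/2,\,\sigma,\,\xi)},$$
where $\mathrm{ev}_w$ evaluates a form at $w$. On the support, $|\mu-qs/2|\le1$, so $s\mu\ge qs^2/2-|s|$. Hence $K_0\in\mathscr K$.

Write $\zeta=(\zeta_0,\eta)$ and $\kappa=i\zeta_0-1$. The multiplier of $T_{K_0}$ acts on $f\in E_2$ by
$$\mathsf n_{b,\xi}(\zeta)f=\int b(\lambda,\omega)\,e^{\kappa(\lambda t+qt^2/2)+it\eta\cdot\omega}f(\lambda+qt,\omega,\xi)\,dt\,d\lambda\,d\omega. \tag{2.4}$$
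Let
$$D_0=\lambda(\partial_x-1)+\omega\cdot\partial_y+q(\omega,\xi)\,\partial_\lambda .$$
Its symbol $\mathsf d(\zeta):E_1\to E_2$ is $\mathsf d(\zeta)\alpha=(\kappa\lambda+i\eta\cdot\omega)\alpha+q\,\partial_\lambda\alpha$.

**Lemma 2.3.** *There are $c>0$ and finitely many pairs $(b,\xi)$ with the following property. If $\mathsf n$ is the column of the corresponding $\mathsf n_{b,\xi}$, then for all $\zeta$,*
$$|\mathsf d(\zeta)\alpha|\ge c\langle\zeta\rangle|\alpha|,\qquad |\mathsf n(\zeta)f|\ge c\langle\zeta\rangle^{-1}|f|\quad\text{whenever } f\perp\operatorname{ran}\mathsf d(\zeta).$$

*Proof.* The normalized symbols $\langle\zeta\rangle^{-1}\mathsf d$ and $\langle\zeta\rangle\mathsf n_{b,\xi}$ are continuous on the radial compactification. By compactness it suffices to show, at each point, that the first is injective and that its range contains the common kernel of all the others.

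*Finite $\zeta$.* Write $\alpha=\alpha_0\lambda+\alpha'$ with $\alpha'$ linear in $w'$. The $\lambda E_1$-component of $\mathsf d\alpha$ is $\lambda(\kappa\alpha+i\alpha_0\,\eta\cdot\omega)$. This is a triangular function of $\alpha$, and it is invertible because $\kappa\neq0$. So $\mathsf d$ is injective and $E_2=\operatorname{ran}\mathsf d\oplus E_2'$.

We have $\mathsf n_{b,\xi}\mathsf d=0$, since the integrand in (2.4) is then a $t$-derivative. It remains to consider $f\in E_2'$ killed by every $\mathsf n_{b,\xi}$. For such $f$, the $t$-integral in (2.4) is $f(\omega,\xi)$ times
$$\int e^{\kappa qt^2/2+(\kappa\lambda+i\eta\cdot\omega)t}\,dt .$$
This Gaussian integral converges and is never zero. As $b$ is arbitrary, $f=0$ on $\Omega\times\Xi$. By (P), $f=0$.

*At infinity.* The normalized $\mathsf d$ is multiplication by $i\hat\zeta\cdot v$, which is injective. By Lemma 2.2(c), an element $f$ of the common kernel vanishes on $O\times\Xi$, where $O=\hat\zeta^\perp\cap((-1,1)\times\Omega)$. The set $O$ is nonempty, because every hyperplane meets the 2-plane $\{0\}\times\Pi$ in at least a line. It is symmetric and generates an open cone in $\hat\zeta^\perp$. By (P), $f$ vanishes on $\hat\zeta^\perp\times\mathfrak g$, so it is divisible by $\hat\zeta\cdot v$. ∎

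Fix this finite list, which does not depend on $r$. Let $\mathcal N_0$ be the multiplier $\mathsf n$.

### 2.4 Rescaling

Put $\epsilon=\sqrt h$, $\delta_\epsilon(x,y)=(\epsilon^2x,\epsilon y)$, and
$$f_\epsilon(z,\lambda,w')=e^xf(\delta_\epsilon z,\epsilon\lambda,w').$$
Define $D_\epsilon$ on $E_1$-valued functions, and $\mathcal N_\epsilon$ on $E_2$-valued functions, by
$$D_\epsilon\alpha_\epsilon=\epsilon\,(X^r\alpha)_\epsilon,\qquad
\mathcal N_\epsilon f_\epsilon(z)=\Big(\epsilon^{-1}e^x\!\int b(\lambda,\omega)\,If(\delta_\epsilon z,\epsilon\lambda,\omega,\xi)\,d\lambda\,d\omega\Big)_{(b,\xi)} . \tag{2.5}$$

**Lemma 2.4.** *There is $C$ independent of $r$ such that, for fixed small $r$ and $\epsilon\to0$,*
$$\|D_\epsilon-D_0\|_{H^i\to H^i}\le Cr+o(1)\qquad(0\le i\le j+1),$$
$$\|\mathcal N_\epsilon-\mathcal N_0\|_{H^j\to H^{j+1}}\le Cr+o(1),\qquad \|\mathcal N_\epsilon D_\epsilon\|_{H^{j-1}\to H^{j+1}}=o(1).$$

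*Proof.* We have
$$D_\epsilon=\lambda(\partial_x-1)+\omega\cdot\partial_y+Q^0\partial_\lambda+\epsilon\sum_{l\ne0}Q^l\partial_{w^l},$$
with each $Q^l$ evaluated at $(\pi_r\delta_\epsilon z,\epsilon\lambda,w')$. The point $z_0=\pi_r\delta_\epsilon z$ satisfies $|z_0|\le2r$, and its $z$-derivatives of positive order are $O_r(\epsilon)$. This gives the first estimate.

Use (2.2) to regard $(t,\lambda,\omega)=(\mathsf t,\mathsf l,\mathsf o)$ and $w(t)=(\mathsf L,\mathsf W)$ as functions of $(z,s,\mu,\sigma)$. Let $J$ be the Jacobian of $(s,\mu,\sigma)\mapsto(t,\lambda,\omega)$. Change variables in (2.5), and then replace $(s,\mu)$ by $(\epsilon s,\epsilon\mu)$. Each component of $\mathcal N_\epsilon$ becomes $T_{K_\epsilon}$, where
$$K_\epsilon=e^{-s\mu}\,b(\mathsf l/\epsilon,\mathsf o)\,\chi(\mathsf t)\,J\ \mathrm{ev}_{(\mathsf L/\epsilon,\mathsf W)}. \tag{2.6}$$
Here $\mathsf t,\mathsf l,\mathsf o,\mathsf L,\mathsf W,J$ are evaluated at $(\delta_\epsilon z,\epsilon s,\epsilon\mu,\sigma)$, and $K_\epsilon$ is extended by zero.

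On the support, $|\mathsf l|\le\epsilon$, $|\mathsf t|\asymp\epsilon|s|$ and $\epsilon|\mu|\lesssim|\mathsf l|+|\mathsf t|$. Also $\epsilon^2s\mu=x(\mathsf t)-x(0)$. With (2.1), these give
$$|\mu|\le C(1+|s|),\qquad s\mu\ge cs^2-C .$$
The functions $\mathsf l$ and $\mathsf L$ vanish at $s=\mu=0$. So all derivatives of $\mathsf l/\epsilon$ and $\mathsf L/\epsilon$ are $O(1+|s|+|\mu|)$, uniformly in $\epsilon$. Hence, for fixed $r$, the family $K_\epsilon$ is bounded in $\mathscr K$.

Put $\mathsf c=|(0,\sigma)|_{g(z_0)}^{-1}$ and $\mathsf q=Q^0(z_0,(0,\mathsf c\sigma,\xi))$. To first order in $(t,\lambda)$, (2.2) reads $s=\mathsf ct$ and $\mu=\lambda+\mathsf qt/(2\mathsf c)$, while $\mathsf L=\mathsf c\lambda+\mathsf qt$. Define
$$K^{z_0}=\mathsf c^{-1}e^{-s\mu}\,b\Big(\mu-\frac{\mathsf qs}{2\mathsf c^2},\sigma\Big)\,\mathrm{ev}_{(\mathsf c\mu+\mathsf qs/(2\mathsf c),\ \mathsf c\sigma,\ \xi)} .$$
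By Taylor's formula, $K_\epsilon-K^{\pi_r\delta_\epsilon z}\to0$ with all derivatives on bounded sets of $(s,\mu)$, uniformly in $z$. Both families are bounded in $\mathscr K$, so this convergence holds in $\mathscr K$.

The map $z_0\mapsto K^{z_0}\in\mathscr K$ is smooth near $0$, does not depend on $r$, and equals $K_0$ at $z_0=0$. So each seminorm of $K_\epsilon-K_0$ is at most $Cr+o(1)$. Lemma 2.2(a) gives the second estimate.

Finally, $I(X^r\alpha)=-\int\chi'(t)\,\alpha(\gamma(t),w(t))\,dt$. So $\mathcal N_\epsilon D_\epsilon$ has the amplitude (2.6), acting on $E_1$, with $\chi$ replaced by $-\epsilon\chi'$. This amplitude is $O_r(\epsilon)$ in $\mathscr K$, and it vanishes for $|s|\le1$ when $\epsilon$ is small. Lemma 2.2(b) gives the third estimate. ∎

### 2.5 Proof of Proposition 2.1

Let $\theta>0$ be small. Choose $r$, and then $\epsilon$, so small that the three norms in Lemma 2.4 are at most $\theta$. The constants in (2.7)–(2.9) depend only on the model.

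Let $R$ be the multiplier $(\mathsf d^*\mathsf d)^{-1}\mathsf d^*$. By Lemma 2.3 it maps $H^j$ to $H^{j+1}$, and $RD_0=1$. Thus $RD_\epsilon$ is invertible on $H^{j+1}$. Put
$$\alpha=(RD_\epsilon)^{-1}Rf_\epsilon,\qquad Y=f_\epsilon-D_\epsilon\alpha .$$
Then $RY=0$, which means that $\hat Y(\zeta)\perp\operatorname{ran}\mathsf d(\zeta)$. By Plancherel and Lemmas 2.3 and 2.4,
$$\|Y\|_j\le C\|\mathcal N_0Y\|_{j+1}\le C\|\mathcal N_\epsilon f_\epsilon\|_{j+1}+C\theta\big(\|Y\|_j+\|\alpha\|_{j-1}\big). \tag{2.7}$$

Since $f_\epsilon$ is independent of $\lambda$, the $\lambda E_1$-components of $D_\epsilon\alpha$ and $-Y$ agree. Write $\alpha=\alpha_0\lambda+\alpha'$. By (H1), the coefficient of $\lambda^2$ in $D_\epsilon\alpha$ is exactly $(\partial_x-1)\alpha_0$. As $(\partial_x-1)^{-1}$ is bounded on every Sobolev space, $\|\alpha_0\|_j\le C\|Y\|_j$.

The coefficient of $\lambda$ is $(\partial_x-1)\alpha'+\omega\cdot\partial_y\alpha_0$ plus a component of $(D_\epsilon-D_0)\alpha$. Therefore $\|\alpha'\|_{j-1}\le C\|Y\|_j+C\theta\|\alpha\|_{j-1}$. For small $\theta$ we obtain
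$$\|\alpha\|_{j-1}\le C\|Y\|_j. \tag{2.8}$$

Insert (2.8) in (2.7) and absorb the error. Sobolev embedding then gives
$$\sup|f_\epsilon|\le C\|Y+D_\epsilon\alpha\|_{j-2}\le C\|\mathcal N_\epsilon f_\epsilon\|_{j+1}. \tag{2.9}$$
The left side equals $\sup e^{x/h}|f|$. The function $If$ is supported in a fixed bounded set of $z$, so $\mathcal N_\epsilon f_\epsilon$ is supported in a set of volume $O(\epsilon^{-n-1})$. Estimating its derivatives by (2.5) gives (2.3). ∎

## 3. The nonlinear step

A pair $(g,A)$ is in *normal form* if $g=dx^2+g_{ij}\,dy^idy^j$ and $A=A_i\,dy^i$. For two such pairs put
$$k=\tilde g-g,\qquad a=\tilde A-A,\qquad f=-\tfrac12k(v,v)+\langle\xi,a(v)\rangle. \tag{3.1}$$
Then $f$ is an $E_2'$-valued function of $z$, and $|f|\asymp|k|+|a|$.

**Proposition 3.1.** *Let two pairs in normal form on an open set $V\ni0$ coincide on $\{x\ge0\}$. Let $\mathcal F$ be a fan at $0$ that is convex for $x$. Let $T>0$ be so small that trajectories from $\mathcal F$ stay in $V$ and satisfy $\ddot x>0$ for $|t|\le T$. Suppose that, for all states $\phi$ near $\mathcal F$,*
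$$\tilde\Phi_{2T}\Phi_{-T}\,\phi=\Phi_{T+\tau(\phi)}\,\phi,\qquad\text{where }\tau(\phi)\to0\text{ as }\phi\to\mathcal F. \tag{3.2}$$
*Then the pairs coincide near $0$.*

*Proof.* **Step 1: a quadratic estimate.** Use the momentum $P=v^\flat-\langle\xi,A\rangle$. The product of the canonical and Lie–Poisson structures on $T^*V\times\mathfrak g$ has Hamiltonian vector fields
$$X_B=\partial_PB\cdot\partial_z-\partial_zB\cdot\partial_P-[\nabla_\xi B,\xi]\cdot\partial_\xi .$$
Wong's equations are the flow of $H=\frac12|P+\langle\xi,A\rangle|_g^2$, and likewise for $\tilde H$. The two definitions of momentum agree where $x>0$, so (3.2) also holds in these coordinates. Moreover $\tilde H-H=f+O(|k|^2+|a|^2)$. The remainder is a sum of smooth multiples of products of two components of $(k,a)$.

Put
$$\Delta(t)=\tilde\Phi_{t+T}\Phi_{-T}\phi-\Phi_t\phi,\qquad \mathsf e=\max_{|t|\le T,\ |\beta|\le2}|\partial_z^\beta f(\gamma_\phi(t))| .$$
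For $\phi\in\mathcal F$ the trajectory lies in $\{x\ge0\}$, so $\Delta=0$. Hence $\Delta$ and $\tau$ are small on a small neighbourhood $\mathcal U$ of $\mathcal F$. On $\mathcal U$, Gronwall's inequality gives $|\Delta|\le C\mathsf e$. Taylor's formula at $\Phi_t\phi$ then gives
$$\dot\Delta=dX_H(\Phi_t\phi)\,\Delta+X_f(\Phi_t\phi)+O(\mathsf e^2),\qquad\Delta(-T)=0 .$$
Let $\mathcal I=\int_{-T}^Tf\circ\Phi_t\,dt$. Since $\Phi_t$ preserves the Poisson structure, Duhamel's formula yields
$$(d\Phi_T)^{-1}\Delta(T)=X_{\mathcal I}(\phi)+O(\mathsf e^2).$$

By (3.2), $\Delta(T)=\tau X_H(\Phi_T\phi)+O(\tau^2)$. As $X_H\neq0$ and $\tau$ is small, $|\tau|\le C\mathsf e$. Thus $X_{\mathcal I}=\tau X_H+O(\mathsf e^2)$ at $\phi$, and so
$$d_{z,P}\,\mathcal I=\tau\,d_{z,P}H+O(\mathsf e^2)\qquad\text{on }\mathcal U. \tag{3.3}$$

**Step 2: localization.** Make $g(0)$ Euclidean by a linear change in $y$. Then replace the coordinate $x$ by $x-\delta|y|^2$. For small $\delta>0$ and a smaller $\mathcal U$, we still have a positive lower bound for $\ddot x$ when $\phi\in\mathcal U$ and $|t|\le T$. The vector field $\partial_x$ and the forms $dy^i$ are unchanged. So (H1) holds, and $f$ is still $E_2'$-valued. It is now supported in $\{x\le-\delta|y|^2\}$.

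Choose $\Omega$ as in (H2), so small that the states $(0,(0,\omega),\xi)$ with $(\omega,\xi)\in\overline\Omega\times\Xi$ lie in $\mathcal U$. Fix $r$ and $\chi$ as in Proposition 2.1. After adjusting the constants, (2.1) also holds for the true trajectories with $\phi\in\mathcal U$ and $|t|\le T$.

For small $c>0$ let $f^c=\chi_1(x)f$, where $\chi_1=1$ for $x\ge-2c$ and $\chi_1=0$ for $x\le-3c$. Then $f^c\in C_c^\infty(B_r;E_2')$, with support in $\{|z|\le C\sqrt c\}$. Put
$$m(s)=\sup_{x\ge-s}|f^c|,\qquad s\in\mathbb R .$$
We use the standard interpolation inequality on half-spaces. For $0<\theta<1$ and a function $U$ with bounded derivatives,
$$\sup_{x\ge-s}|\partial^\beta U|\le C\Big(\sup_{x\ge-s}|U|\Big)^{\theta}. \tag{3.4}$$
Here $C$ depends on $\beta$, $\theta$ and finitely many derivative bounds for $U$, but not on $s$. Fix $\theta$ by $2\theta^2=3/2$.

Let $h<c/C_0$ be small, and let $x\ge-c$, $|\lambda|\le\sqrt h$, $\omega\in\Omega$, $\xi\in\Xi$. By (2.1), the trajectory satisfies $x(t)\ge x-C_0h>-2c$, and $x(t)>0$ once $|t|\ge C_1\sqrt c$. Hence $If^c=0$ unless $|z|\le C_2\sqrt c$. The constants $C_1,C_2$ do not depend on $c$.

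Now fix $c$ so small that the following hold whenever $|z|\le2C_2\sqrt c$:

* the state $\phi=\phi(z,\lambda,\omega,\xi)$ lies in $\mathcal U$;
* for $|t|\le C_1\sqrt c$ we have $|t|<T$, $\chi(t)=1$ and $\gamma(t)\in B_r$.

For such $z$ it follows that $If^c(z,\lambda,\omega,\xi)=\mathcal I(\phi)$.

Along the curve $x\mapsto\phi(x,y,\lambda,\omega,\xi)$, both $H$ and $\xi$ are constant. So (3.3) and (3.4) give
$$|\partial_xIf^c|\le C\,m(C_0h-x)^{2\theta}\qquad(x\ge-c).$$
Integrate from $x=C_0h$, beyond which $If^c$ vanishes. Since $m$ is nondecreasing, $|If^c|$ obeys the same bound. The functions $If^c(\cdot,\lambda,\omega,\xi)$ have uniformly bounded derivatives, so a second application of (3.4) gives
$$|\partial_z^\beta If^c|\le C_\beta\, m(C_0h-x)^{3/2}\qquad(x\ge-c), \tag{3.5}$$
with $C_\beta$ independent of $h$.

**Step 3: iteration.** Let $\mathsf M(h)=\sup e^{x/h}|f^c|$. For every $s$ we have $m(s)\le e^{2s/(3h)}\mathsf M(3h/2)$. Therefore
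$$e^{x/h}\,m(C_0h-x)^{3/2}\le e^{C_0}\,\mathsf M(3h/2)^{3/2}.$$
For $x<-c$ we simply have $e^{x/h}|\partial_z^\beta If^c|\le Ce^{-c/h}$. Combining (2.3) and (3.5), and increasing $N$ to absorb constants, we obtain for all small $h$
$$\mathsf M(h)\le h^{-N}\max\big\{\mathsf M(3h/2)^{3/2},\ e^{-c/h}\big\}.$$
Put $L(h)=\max\{h\log\mathsf M(h),-c\}$. Then
$$L(h)\le L(3h/2)+Nh|\log h| .$$
For $h_i=(2/3)^ih_0$, summing gives
$$L(h_i)\le L(h_0)+C_3h_0|\log h_0|,$$
with $C_3$ independent of $i$ and of the small number $h_0$.

Since $f^c$ is smooth and vanishes for $x\ge0$, we have $\mathsf M(h)=O(h^K)$ for every $K$. So we can fix a small $h_0$ with $L(h_0)\le-(C_3+1)h_0|\log h_0|$. Then $L(h_i)\le-c'$ for all $i$, where $c'=h_0|\log h_0|>0$. It follows that
$$|f^c(z)|\le e^{-(x+c')/h_i}\qquad\text{for all }i .$$
Letting $i\to\infty$ shows that $f^c=0$ for $x>-c'$. ∎

## 4. The local theorem

Put both systems in normal form on a collar $\{x\le0\}$ of the boundary. To do this, use boundary normal coordinates and the gauge transformation solving $\partial_xu=-A(\partial_x)u$ with $u|_{x=0}=1$. Neither the lens data nor $i^*A$ changes. In normal form,
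$$\ddot x=\tfrac12\,\partial_xg_{ij}\,\dot y^i\dot y^j-\langle\partial_xA_i,\xi\rangle\,\dot y^i. \tag{4.1}$$
We keep the notation (3.1).

**Lemma 4.1.** *Assume the hypotheses of Theorem B, except for $i^*A=i^*\tilde A$.*

*(a) The fan $\mathcal F$ is convex for both systems. Near $p$, the form $i^*a$ is closed and $\mathfrak z$-valued.*

*(b) If $i^*a=0$ near $p$, then $k$ and $a$ vanish to infinite order on $\partial M$ near $p$.*

*Proof.* Extend each pair smoothly, in normal form, to small $x>0$. Take $y$ near $p$, a unit vector $\omega\in T_y\partial M$ near $\Pi$, and $\xi\in\Xi$. Let $q>0$ and $\tilde q$ be the values of (4.1) at this tangent state for the two systems.

Start both trajectories at $(0,y)$ with colour $\xi$ and velocity $(-\epsilon,\sqrt{1-\epsilon^2}\,\omega)$. For $t=O(\epsilon)$,
$$x(t)=-\epsilon t+\tfrac12qt^2+O(\epsilon^3),\qquad \tilde x(t)=-\epsilon t+\tfrac12\tilde qt^2+O(\epsilon^3).$$
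Hence $\ell=2\epsilon/q+O(\epsilon^2)$. If $\tilde\ell=\ell$, it follows that $\tilde q=q$. So under either alternative in Theorem B, $\tilde q>0$ and $\tilde\ell=O(\epsilon)$.

(a) The exit point is $y+\ell\omega+O(\epsilon^2)$, so $\tilde\ell=\ell+O(\epsilon^2)$. The exit colour is $\xi-\ell[A(\omega),\xi]+O(\epsilon^2)$, so $[a(\omega),\xi]=0$. The admissible $\omega$ span $T_y\partial M$ and $\Xi$ spans $\mathfrak g$, so $i^*a$ is central.

The purely tangential Christoffel symbols of the two metrics agree on the boundary. Comparing tangential exit velocities to order $\epsilon$ therefore gives $\langle(\tilde F-F)(\omega,\partial_{y^i}),\xi\rangle=0$. Hence $d(i^*a)=i^*(\tilde F-F)=0$.

(b) Suppose $f=x^mf_m+O(x^{m+1})$, where $m\ge1$ and $f_m$ is independent of $x$. We show that $f_m=0$.

Along the first trajectory, for $t=O(\epsilon)$, we have $\tilde X-X=O(|x|^{m-1})=O(\epsilon^{2m-2})$. By Gronwall's inequality, the two states differ by $O(\epsilon^{2m-1})$ and the two positions differ by $O(\epsilon^{2m})$.

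The exit points agree, so $\tilde y(\tilde\ell)=y(\ell)=\tilde y(\ell)+O(\epsilon^{2m})$. Since $\dot{\tilde y}=\omega+O(\epsilon)$, this gives $\tilde\ell-\ell=O(\epsilon^{2m})$. Since $\dot{\tilde x}=O(\epsilon)$ and $\tilde x(\tilde\ell)=0=x(\ell)$, we get
$$\tilde x(\ell)-x(\ell)=O(\epsilon^{2m+1}).$$

On the other hand, (4.1) gives
$$\ddot{\tilde x}-\ddot x=-m\,x(t)^{m-1}f_m(y,\omega,\xi)+O(\epsilon^{2m-1}).$$
Integrating twice,
$$\tilde x(\ell)-x(\ell)=-m\,\epsilon^{2m}f_m(y,\omega,\xi)\int_0^{2/q}\Big(\frac2q-t\Big)\Big(\frac{qt^2}2-t\Big)^{m-1}dt+O(\epsilon^{2m+1}).$$
The integrand has constant sign, so $f_m(y,\omega,\xi)=0$. By (P), $f_m=0$ on a neighbourhood of $p$ that does not depend on $m$. Induction on $m$ proves (b). ∎

**Proof of Theorem B.** By Lemma 4.1, the two normal forms have a common smooth extension to $x\ge0$ near $p$. Fix a small $T$. For $\phi$ near $\mathcal F$, the function $x(t)$ is strictly convex on $[-T,T]$ and positive at both ends.

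If $x(t)\geq0$ throughout, then (3.2) holds with $\tau=0$. Otherwise the trajectory crosses $\{x<0\}$ exactly once, entering transversally at a state near $\mathcal F$. The trajectory of the second system with this entry state has the same exit state. So (3.2) holds with $\tau=\ell-\tilde\ell$. Both travel times tend to zero as $\phi\to\mathcal F$, because $\mathcal F$ is convex for both systems.

By Proposition 3.1, the two normal forms coincide near $p$. ∎

**Proof of Corollary C.** Let $\nu$ be the outer normal. Let $e_1,e_2$ span a plane $\Pi\subset T_p\partial M$ on which the second fundamental form $\Lambda$ is positive definite.

Tam's theorem [T] states that the image of an adjoint orbit of a compact connected group under a linear map to $\mathbb R^2$ is convex. Apply it to $\xi\mapsto(\langle F(e_i,\nu),\xi\rangle)_{i=1,2}$. The barycentre of $\mathcal O$ is central, hence zero. So some $\xi_0\in\mathcal O$ is mapped to $0$.

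It follows that $X^2x=\Lambda(v,v)+\langle F(v,\nu),\xi\rangle>0$ for all unit $v\in\Pi$ and all $\xi$ near $\xi_0$. Every neighbourhood of $\xi_0$ in $\mathcal O$ spans $\mathfrak g$, since $\mathcal O$ is connected, real analytic and spans $\mathfrak g$. So there is a convex fan at $p$. Lemma 4.1(a) gives $i^*A=i^*\tilde A$ near $p$, and Theorem B applies. ∎

## 5. The global theorems

### 5.1 Proof of Theorem D

For $\min\rho\le s<0$ put $U_s=\{\rho>s\}$. A *partial equivalence* on $U_s$ is a smooth map $(\psi,u):U_s\to\tilde M\times G$ that satisfies (1.1) and such that $\psi$ sends interior points to interior points. We do not require $\psi$ to be injective.

There is at most one partial equivalence on $U_s$. Indeed, the gradient flow of $\rho$ shows that each component of $U_s$ meets $\partial M$. Near $\partial M$ the local isometry $\psi$ is determined by normal geodesics, so it is determined on each component. Then $u$ is determined by
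$$du=u\,\psi^*\tilde A-Au. \tag{5.1}$$

The proof of Theorem B shows that the two normal forms agree on a collar. So a partial equivalence exists for $s$ close to $0$. From now on let $s$ be the infimum of the values for which one exists. By uniqueness, one exists on $U_s$ itself.

**Extension to the closure.** Near a point of $\{\rho=s\}$, the set $U_s$ is either a half-ball or a ball minus a submanifold of codimension at least two. The differentials $d\psi$ and $du$ are bounded. So $(\psi,u)$ is locally Lipschitz and extends continuously to $\overline{U_s}$. In local coordinates, (5.1) and the equation $\nabla d\psi=0$ then bound all higher derivatives inductively. Hence the extension is smooth on $\overline{U_s}$ and satisfies (1.1).

**The value $s$ equals $\min\rho$.** Suppose not, and let $\Sigma=\{\rho=s\}$. Take $p\in\Sigma$ and $\phi\in\mathcal F_p$. By hypothesis 3, the maximal trajectory through $\phi$ lies in $U_s$ except at time $0$. Its image under $\Psi$ is a trajectory of the second system with the same entry state.

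If $\psi(p)$ lay on $\partial\tilde M$, the first return of this image to the boundary would be tangential. This contradicts $\mathcal S=\tilde{\mathcal S}$ and hypothesis 3. So $\psi(\Sigma)$ lies in the interior, and $\tilde\ell=\ell$ for these trajectories.

Let $(x,y)$ be normal coordinates about $\Sigma$, with $x>0$ in $U_s$. For small $x\ge0$ we have
$$\psi(x,y)=\widetilde{\exp}_{\psi(0,y)}\big(x\,d\psi(\partial_x)\big),\qquad \partial_xu=u\,(\psi^*\tilde A)(\partial_x)-A(\partial_x)\,u .$$
Use these formulas to extend $(\psi,u)$ smoothly to small $x<0$. The extended $\psi$ is a local diffeomorphism into the interior of $\tilde M$. Define $(g',A')$ near $\Sigma$ by
$$g'=\psi^*\tilde g,\qquad \psi^*\tilde A=u^{-1}du+u^{-1}A'u .$$
This pair equals $(g,A)$ for $x\ge0$. By the Gauss lemma $g'=dx^2+g'_{ij}dy^idy^j$, and by construction $A'(\partial_x)=A(\partial_x)$. So one common gauge transformation puts both pairs in normal form.

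We now verify (3.2) at $p$. Choose a neighbourhood $V$ of $p$ on which $\psi$ is injective, and then a small $T$. Let $\phi$ be near $\mathcal F_p$. Its trajectory enters and leaves $M$ transversally, and lies in $U_s$ for $|t|\ge T/2$.

Let $\tau=\ell-\tilde\ell$, evaluated at the entry state of this trajectory. By transversality, both travel times are continuous at the entry states coming from $\mathcal F_p$, and we saw that they agree there. So $\tau\to0$ as $\phi\to\mathcal F_p$.

Consider the trajectory of the second system with the same entry state and entry time. Following it forward from its entry, we find it at $\Psi\Phi_{-T}\phi$ at time $-T$. It has the same exit state, reached earlier by $\tau$. Following it backward from its exit, we find it at $\Psi\Phi_{T+\tau}\phi$ at time $T$. By continuous dependence, it stays in $\psi(V)$ between these times. Pulling back by $\Psi$ gives (3.2) for $(g,A)$ and $(g',A')$.

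Proposition 3.1 shows that $(g',A')=(g,A)$ near every $p\in\Sigma$. Since $\Sigma$ is compact, we obtain a partial equivalence on some $U_{s'}$ with $s'<s$. This contradicts the choice of $s$.

**Conclusion.** We now have $\overline{U_s}=M$, so (1.1) holds on $M$. Since $d\psi$ is invertible, $\psi$ sends interior points to interior points. Thus $\psi$ is a local diffeomorphism of compact connected manifolds with $\psi^{-1}(\partial\tilde M)=\partial M$, and so it is a covering map. It has one sheet, because it is the identity on the boundary. ∎

### 5.2 Proof of Theorem A

**The hypotheses of Theorem D hold.** Put $\rho_1=x+Cx^2$ near $\partial M$. On the boundary, $X^2\rho_1=X^2x+2C(Xx)^2$, which is positive at all states when $C$ is large. So on a thin collar $-d\le x\le0$, the function $\rho_1$ is strictly YM-convex and increasing in $x$. Write $\rho_1|_{x=-d}=-4\beta$.

Let $\rho_2$ be the given strictly YM-convex function, scaled and translated to take values in $(-3\beta,-\beta)$. Choose a smooth convex function $\kappa$ with $\kappa(t)=\max(t,0)$ for $|t|\ge\beta$. Set
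$$\rho=\rho_2+\kappa(\rho_1-\rho_2)\ \text{ on the collar},\qquad \rho=\rho_2\ \text{ elsewhere}.$$
Then $\rho$ is smooth and equals $\rho_1$ near $\partial M$. It is strictly YM-convex, because on the collar
$$X^2\rho\ge\kappa'X^2\rho_1+(1-\kappa')X^2\rho_2>0 .$$

Averaging over $\pm v$ gives $\operatorname{Hess}\rho>0$. So $\rho<0$ in the interior, and all its critical points are nondegenerate minima. By Morse theory there is exactly one, and $M$ is a ball.

Every fan tangent to a regular level set of $\rho$ is convex for $\rho$. Since $X^2\rho$ has a positive lower bound, every trajectory through an interior point reaches $\partial M$ transversally in both directions. Hypotheses 1–3 of Theorem D follow. The boundary fans are convex for the second system by assumption.

**Part (a).** By Theorem D, it suffices to show that $\mathcal S=\tilde{\mathcal S}$. Identify both the strictly inward and the strictly outward states with
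$$\mathcal B=\{(y,v',\xi):\ v'\in T_y\partial M,\ |v'|<1,\ \xi\in\mathcal O\}.$$
Put $\eta=v'^{\,\flat}-\langle\xi,i^*A\rangle$. The symplectic form of $T^*M\times\mathcal O$ restricts on $\mathcal B$ to the sum of the canonical form in $(y,\eta)$ and the orbit form. This form is the same for both systems, because $i^*g=i^*\tilde g$ and $i^*A=i^*\tilde A$.

The map $\mathcal S$ is a diffeomorphism of $\mathcal B$. Since $\tilde{\mathcal E}=\mathcal E$, the map $\tilde{\mathcal S}$ is defined on all of $\mathcal B$. By strict convexity its exits are transversal, so it maps $\mathcal B$ smoothly into $\mathcal B$. Both maps are symplectic, being Poincaré maps of Hamiltonian flows on an energy level.

Hence $\mathcal R=\tilde{\mathcal S}\circ\mathcal S^{-1}$ is symplectic, and $\mathcal E=\tilde{\mathcal E}$ says that $y\circ\mathcal R=y$. So $\mathcal R$ preserves the Hamiltonian vector fields $-\partial_{\eta_i}$ of the functions $y^i$. In the coordinates $(y,\eta,\xi)$, this means that $\mathcal R-\mathrm{id}$ is constant on each ball $\{y,\xi\text{ fixed}\}$.

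As $|v'|\to1$, strict convexity makes the travel times of both systems tend to zero. So $\mathcal R-\mathrm{id}\to0$ at the edge of each ball. Thus $\mathcal R=\mathrm{id}$, which proves (a).

**Part (b).** By Lemma 4.1(a), the form $i^*\tilde A-i^*A$ is closed and $\mathfrak z$-valued. Since $\partial M$ is a sphere of dimension at least two, it equals $i^*d\chi$ for some $\chi:M\to\mathfrak z$.

The connection $A+d\chi$ is the gauge transform of $A$ by $e^\chi$, and it has the same Wong equations as $A$. Theorem D gives an equivalence $(\psi,u_1)$ from $(M,g,A+d\chi)$ to $(\tilde M,\tilde g,\tilde A)$. The pair $(\psi,e^\chi u_1)$ has the required properties. ∎
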